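\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}

\begin{document}
\title[One-ninth pinched holomorphic sectional curvature]{Manifolds with one-ninth pinched holomorphic sectional curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a compact K\"ahler surface whose holomorphic sectional curvature is positive and pointwise strictly $\frac19$-pinched is biholomorphic to $\PP^2$ or $\PP^1\times\PP^1$. This answers a question of Yang and Zheng, and the constant is sharp. In every dimension we show that the same pinching excludes the blow-up of a point, and we find the best pinching constant, among all K\"ahler metrics, for a family of projectivized bundles. Finally we show that strictly $\frac19$-pinched threefolds are Fano, which is again sharp, and that strictly $\frac14$-pinched threefolds are homogeneous.
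\end{abstract}

\maketitle

\section{Introduction}

Let $(M^n,g)$, $n\geq 2$, be a compact connected K\"ahler manifold whose holomorphic sectional curvature $H(X)=R_{X\overline XX\overline X}/|X|^4$ is positive. Write $H_{\min}(x)$ and $H_{\max}(x)$ for the extreme values of $H$ at $x\in M$. The {\em local pinching constant} of $g$ is
$$\lambda(g)=\min_{x\in M}\ \frac{H_{\min}(x)}{H_{\max}(x)} .$$
Whenever we write $\lambda(g)$, it is understood that $H>0$. Let $\Lambda(M)$ be the supremum of $\lambda(g)$ over all such K\"ahler metrics on $M$.

The range $\lambda(g)\geq\frac12$ is understood. Its study goes back to Berger \cite{Berger} and Bishop and Goldberg \cite{BG}. Using the uniformization theorems of Mok \cite{Mok} and of Gu and Zhang \cite{GZ}, Yang and Zheng \cite{YZ} showed that $M$ is then a Hermitian symmetric space of rank at most two. Cao and Yang \cite{CY} reached the same conclusion when $\frac12-\varepsilon(n)\leq H\leq 1$, for a constant $\varepsilon(n)>0$ which is not explicit.

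At the other end, the surfaces with $H>0$ are exactly the rational ones, by the work of Hitchin \cite{Hitchin} and S. Zhang \cite{Zhang}. Hitchin constructed a family of such metrics on each Hirzebruch surface ${\mathbb F}_k$, $k\geq1$. Alvarez, Chaturvedi and Heier \cite{ACH} found that the best pinching in this family is $(2k+1)^{-2}$, which is $\frac19$ on ${\mathbb F}_1$. Yang and Zheng \cite{YZ} studied the pinching of $U(n)$-invariant metrics on Hirzebruch manifolds. They asked {\em whether a compact K\"ahler surface with $\lambda(g)>\frac19$ must be biholomorphic to $\PP^2$ or $\PP^1\times\PP^1$.}

The main purpose of this paper is to answer this question affirmatively (Theorem \ref{thm:surf}). We first give examples with explicit pinching. We then prove restrictions on the submanifolds of a pinched manifold, which the examples show to be sharp, and apply them in dimensions two and three.

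The method comes from the work of Ni, Wang and Zheng \cite{NWZ} on positive orthogonal Ricci curvature. In Theorem 4.2 and Corollary 4.3 of that paper, the curvature hypothesis is integrated over a curve and the second fundamental form is discarded because of its sign. What remains is a strict inequality between integers, to which the theory of rational curves can be applied. We use pinching to obtain the positivity of a weighted sum of holomorphic sectional and orthogonal bisectional curvatures. The second fundamental form enters these two terms with opposite signs, and for suitable weights it can still be discarded.

We begin with the examples. For a vector bundle $E$, we write $\PP(E)$ for the bundle of lines in $E$.

\begin{theorem}\label{thm:ex}
Let $m,p,k\geq1$ be integers, and let $E=\OO(-a_0)\oplus\cdots\oplus\OO(-a_p)$ over $\PP^m$, with $0\leq a_j\leq k$. Then $\PP(E)$ carries a K\"ahler metric with
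$$\frac{2}{(2k+1)^2}\leq H\leq 2 .$$
\end{theorem}

The metric is the standard one on a projectivized bundle, used in \cite{Hitchin,AHZ,NWZ}. For $p=1$ the estimate is known \cite{ACH,YZ}.

In the opposite direction we have the following inequality, which assumes no symmetry of the metric.

\begin{theorem}\label{thm:sub}
Let $(M^n,g)$ be a compact K\"ahler manifold with K\"ahler form $\omega$ and with $\lambda(g)>(2\kappa+1)^{-2}$, where $\kappa>0$. Let $V$ be a compact complex submanifold of dimension $m\geq1$ and codimension $p\geq1$, with normal bundle $N$. If $\kappa p\leq m+1$, or if $V$ is totally geodesic, then
$$\big(\kappa p\,c_1(V)+(m+1)\,c_1(N)\big)\cdot[\omega]^{m-1}>0 .$$
\end{theorem}

\begin{corollary}\label{cor:neg}
If $\lambda(g)>\frac19$, then $M^n$ contains no compact complex submanifold of dimension $m$, with $\frac{n-1}{2}\leq m<n$, whose conormal bundle is ample. In particular, $M$ is not the blow-up of a manifold at a point.
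\end{corollary}

Let $M_{m,p,k}=\PP(\OO\oplus\OO(-k)^{\oplus p})$ over $\PP^m$. The summand $\OO$ defines a section with normal bundle $\OO(-k)^{\oplus p}$, which we call the negative section. Thus $M_{1,1,k}={\mathbb F}_k$, and $M_{n-1,1,1}$ is the blow-up of $\PP^n$ at a point.

\begin{corollary}\label{cor:opt}
If $kp\leq m+1$, then $\Lambda(M_{m,p,k})=(2k+1)^{-2}$. In particular,
$$\Lambda({\mathbb F}_1)=\tfrac19,\qquad \Lambda({\mathbb F}_2)=\tfrac1{25},$$
and the blow-up of $\PP^n$ at a point has $\Lambda=\frac19$ for every $n\geq2$. For arbitrary $m,p,k$, the number $(2k+1)^{-2}$ is the best pinching constant among the K\"ahler metrics for which the negative section is totally geodesic.
\end{corollary}

The last assertion covers every metric invariant under the circle action that rotates the summand $\OO$, and so all toric metrics. We have not determined $\Lambda({\mathbb F}_k)$ for $k\geq3$.

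Our main result is the following.

\begin{theorem}\label{thm:surf}
Let $(M^2,g)$ be a compact K\"ahler surface. If $\lambda(g)>\frac19$, then $M$ is biholomorphic to $\PP^2$ or $\PP^1\times\PP^1$. If $\lambda(g)>\frac1{25}$, then $M$ is a del Pezzo surface.
\end{theorem}

Both constants are sharp, as ${\mathbb F}_1$ and ${\mathbb F}_2$ show. In the Appendix we prove that ${\mathbb F}_1$ is the only further surface which appears when $\lambda(g)=\frac19$.

In dimension three we obtain the following. Here ${\mathbb Q}^3$ is the smooth quadric.

\begin{theorem}\label{thm:three}
Let $(M^3,g)$ be a compact K\"ahler threefold. If $\lambda(g)>\frac19$, then $M$ is Fano. If $\lambda(g)>\frac14$, then $M$ is homogeneous, and it is biholomorphic to one of
$$\PP^3,\quad {\mathbb Q}^3,\quad \PP^1\times\PP^2,\quad \PP^1\times\PP^1\times\PP^1,\quad \PP(T_{\PP^2}).$$
\end{theorem}

The constant $\frac19$ is sharp, since $M_{1,2,1}$ attains it and its negative section has degree zero against the canonical bundle. The first four manifolds in the list have symmetric metrics with $\lambda\geq\frac13$. The K\"ahler-Einstein metric of the flag threefold $\PP(T_{\PP^2})$ has $\lambda=\frac14$ (see \cite{YZ}). We do not know whether another metric on it does better.

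In general dimension we have only a partial result, and it requires global pinching. Recall that a rational curve $f:\PP^1\to M$ is {\em free} if $f^*T_M$ has no summand of negative degree. By its {\em degree} we mean $\deg f^*T_M$.

\begin{theorem}\label{thm:third}
Let $(M^n,g)$ be a compact K\"ahler manifold with $b_2=1$ and $\min_M H>\frac13\max_M H>0$. Then $M$ is Fano, every rational curve in $M$ has degree greater than $\frac{n+1}{3}$, and every rational curve of degree at most $n+1$ is free.
\end{theorem}

For instance, no smooth cubic hypersurface of dimension at least three has such a metric, since it contains lines which are not free. These results suggest the following.

\begin{conjecture}
A compact K\"ahler manifold with $\lambda(g)>\frac13$ is biholomorphic to a rational homogeneous space.
\end{conjecture}

Theorems \ref{thm:surf} and \ref{thm:three} confirm this for $n\leq3$.

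\section{Projectivized bundles}

In this section we prove Theorem \ref{thm:ex}. Throughout the paper, curvature is normalized so that the Fubini-Study metric $\sqrt{-1}\,\partial\overline\partial\log(1+|w|^2)$ has $H=2$.

Put $q=2k+1$. Let $w$ be affine coordinates on $\PP^m$, let $\rho=\log(1+|w|^2)$, and let $z_0,\ldots,z_p$ be the fiber coordinates of $E$ in the standard frame. The standard Hermitian metric of $E$ is $\sum_j e^{a_j\rho}|z_j|^2$. On $\PP(E)$ consider the globally defined form
$$\omega=\sqrt{-1}\,\partial\overline\partial\,\Psi,\qquad \Psi=kq\,\rho+\log\sum_j e^{a_j\rho}|z_j|^2 .$$
It is invariant under $SU(m+1)$, so it is enough to compute over $w=0$.

Let $A$ be the diagonal matrix with entries $a_j$, and define functions on the fiber by
$$\mu=\frac{\langle Az,z\rangle}{|z|^2},\qquad \nu=\frac{|Az|^2}{|z|^2}-\mu^2,\qquad \tau=kq+\mu .$$
Since $0\leq A\leq k$, we have $0\leq\mu\leq k$ and $0\leq\nu\leq\mu(k-\mu)$. Fix a unit vector $v$ in the fiber, and use the coordinates $z=v+\zeta$ with $\zeta\perp v$. Expanding in $w$ gives
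\begin{equation}\label{eq:pot}
\Psi=\log(1+|\zeta|^2)+\tau|w|^2+\tfrac12(\nu-\tau)|w|^4+O(|w|^6).
\end{equation}
So at $(\zeta,w)=(0,0)$, a tangent vector $Z=(Y,W)$ has squared length $|Y|^2+\tau|W|^2$. In particular $\omega$ is a K\"ahler form. At this point we also have
$$\mu_Y=\langle Y,Av-\mu v\rangle,\qquad \mu_{Y\overline Y}=\langle AY,Y\rangle-\mu|Y|^2 ,$$
and therefore
\begin{equation}\label{eq:mu}
|\mu_Y|^2\leq\nu|Y|^2,\qquad -\mu|Y|^2\leq\mu_{Y\overline Y}\leq(k-\mu)|Y|^2 .
\end{equation}

From (\ref{eq:pot}) we read off
\begin{gather*}
\Psi_{Z\overline ZZ\overline Z}=-2|Y|^4+4\mu_{Y\overline Y}|W|^2+2(\nu-\tau)|W|^4,\\
\Psi_{ZZ\overline{w}_l}=2\mu_YW_l,\qquad \Psi_{ZZ\overline\zeta_j}=0 .
\end{gather*}
Hence $R_{Z\overline ZZ\overline Z}=-\Psi_{Z\overline ZZ\overline Z}+4|\mu_Y|^2|W|^2/\tau$. Suppose that $Z$ has unit length, and write $t=|Y|^2$ and $r=\tau|W|^2$, so that $r+t=1$. Then
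\begin{equation}\label{eq:H}
H(Z)=2t^2+4r\Big(\frac{|\mu_Y|^2}{\tau^2}-\frac{\mu_{Y\overline Y}}{\tau}\Big)+2r^2\,\frac{\tau-\nu}{\tau^2}.
\end{equation}

For the upper bound, note that $\tau\geq3k$ and $\nu\leq k^2/4$. By (\ref{eq:mu}), the bracket in (\ref{eq:H}) is at most $(\frac1{36}+\frac13)t\leq t$. Also $(\tau-\nu)/\tau^2\leq1$. So $H\leq2(t+r)^2=2$.

For the lower bound, put $x=\mu/k\in[0,1]$, $s=q+x$ and $y=r/s$. Then $\tau=ks$ and $t=1-sy$. From (\ref{eq:mu}) and (\ref{eq:H}) we get
\begin{eqnarray*}
\tfrac12H(Z)&\geq& t^2-2(1-x)\,ty+\Big(\frac sk-x(1-x)\Big)y^2\\
&=&\big(1-(q+1)y\big)^2+\Big(\frac sk-(1-x)\Big)y^2\\
&\geq&\big(1-(q+1)y\big)^2+\frac{q+1}{q-1}\,y^2 ,
\end{eqnarray*}
where the last step uses $\frac qk-1=\frac{q+1}{q-1}$. For $\beta>0$, the minimum of $(1-\alpha y)^2+\beta y^2$ over all real $y$ is $(1+\alpha^2/\beta)^{-1}$. In our case $\alpha^2/\beta=q^2-1$. Thus $H\geq2/q^2$, and Theorem \ref{thm:ex} is proved. \qed

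\section{Geometric consequences of the pinching condition}

In this section $X$ and $Y$ denote orthonormal tangent vectors of type $(1,0)$, and $B(X,Y)=R_{X\overline XY\overline Y}$. For $0\leq t\leq1$ and $r=1-t$, let $Z_{t,\theta}=\sqrt r\,X+e^{\sqrt{-1}\theta}\sqrt t\,Y$. The K\"ahler symmetries give
\begin{eqnarray}
H(Z_{t,\theta})&=&r^2H(X)+4rt\,B(X,Y)+t^2H(Y)\label{eq:expand}\\
&&+\ 4\sqrt{rt}\ \mbox{Re}\big(e^{-\sqrt{-1}\theta}(ra+tb)\big)+2rt\ \mbox{Re}\big(e^{-2\sqrt{-1}\theta}c\big),\nonumber
\end{eqnarray}
where $a=R_{X\overline XX\overline Y}$, $b=R_{X\overline YY\overline Y}$ and $c=R_{X\overline YX\overline Y}$. Averaging in $\theta$ removes the second line. This device is due to Berger \cite{Berger}, and we use it with unequal weights.

\begin{lemma}\label{lem:pt}
Let $\kappa>0$. If $\lambda(g)\geq(2\kappa+1)^{-2}$, then
$$\kappa H(X)+2B(X,Y)\geq0$$
for every orthonormal pair $X,Y$. If $\lambda(g)>(2\kappa+1)^{-2}$, then the inequality is strict.
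\end{lemma}

\begin{proof}
Put $q=2\kappa+1$, and take $t=1/q$, so that $r=2\kappa/q$. Averaging (\ref{eq:expand}) and multiplying by $q^2$, we obtain
\begin{equation}\label{eq:key}
4\kappa\big(\kappa H(X)+2B(X,Y)\big)=\frac{q^2}{2\pi}\int_0^{2\pi}H(Z_{1/q,\,\theta})\,d\theta-H(Y).
\end{equation}
The right hand side is at least $q^2H_{\min}-H_{\max}$.
\end{proof}

We now integrate this inequality over a submanifold.

\begin{proof}[Proof of Theorem \ref{thm:sub}]
At a point of $V$, choose unitary frames $\{e_i\}$ of $T_V$ and $\{e_\alpha\}$ of its orthogonal complement. Let $\sigma$ be the second fundamental form, with $|\sigma|^2=\sum_{i,j}|\sigma(e_i,e_j)|^2$. Let $S_V$ and $S_N$ be the traces, with respect to $\omega|_V$, of the curvature forms of $\det T_V$ and $\det N$. The curvature formulas for a subbundle and a quotient bundle give
\begin{equation}\label{eq:gauss}
\sum_{i,j}R_{i\overline ij\overline j}=S_V+|\sigma|^2,\qquad \sum_{i,\alpha}R_{i\overline i\alpha\overline\alpha}=S_N-|\sigma|^2 .
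\end{equation}

Let $X$ range over the unit sphere of $T_V$, and $Y$ over the unit sphere of the normal space. The average of $H(X)$ is $\frac{2}{m(m+1)}\sum R_{i\overline ij\overline j}$, and the average of $B(X,Y)$ is $\frac1{mp}\sum R_{i\overline i\alpha\overline\alpha}$. So Lemma \ref{lem:pt} and (\ref{eq:gauss}) yield
$$\kappa p\,\big(S_V+|\sigma|^2\big)+(m+1)\big(S_N-|\sigma|^2\big)>0 .$$
That is,
$$\kappa p\,S_V+(m+1)S_N>(m+1-\kappa p)\,|\sigma|^2 .$$
Under either hypothesis of the theorem, the right hand side is nonnegative. Finally,
$$\int_VS_V\,\omega^m=2\pi m\;c_1(V)\cdot[\omega]^{m-1},\qquad \int_VS_N\,\omega^m=2\pi m\;c_1(N)\cdot[\omega]^{m-1},$$
and the theorem follows by integration.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:neg}]
Suppose that $V$ is such a submanifold, which we may take to be connected. Its codimension satisfies $p\leq m+1$. The line bundle $\det N^*$ is ample, so $V$ is projective.

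By Mori's cone theorem \cite{Mori}, the closed cone of curves of $V$ is generated by its part on which $K_V\geq0$, together with rational curves $C$ satisfying $0<-K_V\cdot C\leq m+1$. On the normalization of such a curve, $N^*$ is a sum of $p$ line bundles of positive degree. Thus $\det N^*\cdot C\geq p$. It follows that $D=pK_V+(m+1)\det N^*$ is nef, and hence $D\cdot[\omega]^{m-1}\geq0$. This contradicts Theorem \ref{thm:sub} with $\kappa=1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:opt}]
Let $V\cong\PP^m$ be the negative section, with hyperplane class $h$. Then $c_1(V)=(m+1)h$ and $c_1(N)=-kp\,h$, so
$$kp\,c_1(V)+(m+1)\,c_1(N)=0 .$$
By Theorem \ref{thm:sub} with $\kappa=k$, we have $\lambda(g)\leq(2k+1)^{-2}$ whenever $kp\leq m+1$ or $V$ is totally geodesic.

The metric of Section 2 has $\lambda\geq(2k+1)^{-2}$. It is invariant under the circle action rotating the summand $\OO$. Since $V$ is a component of the fixed point set, $V$ is totally geodesic for this metric. So the bound is attained in both cases.
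\end{proof}

Next we consider rational curves, which may be singular. Let $f:\PP^1\to M$ be a nonconstant holomorphic map. Put $dA=\frac1{2\pi}f^*\omega$, and let $X$ be a unit vector tangent to $f$, defined away from the zeros of $df$. The degree of $f$ is $\int Ric(X,\overline X)\,dA$. The first assertion of the next lemma is the inequality used in the proof of Theorem 4.2 of \cite{NWZ}.

\begin{lemma}\label{lem:int}
We have $\int H(X)\,dA\geq2$. If $f$ is not free, then there is a line subbundle of $f^*T_M$, smooth and orthogonal to $X$, whose unit vectors $Y$ satisfy $\int B(X,Y)\,dA\leq-1$.
\end{lemma}

\begin{proof}
The saturation of $df(T_{\PP^1})$ is a holomorphic line subbundle of $f^*T_M$ of degree at least $2$. Curvature decreases in holomorphic subbundles, so this degree is at most $\int H(X)\,dA$.

If $f$ is not free, then $f^*\Omega_M$ has a holomorphic line subbundle $L$ of degree at least $1$. The map $L\to\Omega_{\PP^1}=\OO(-2)$ induced by $df$ is zero. So the metric dual $Y$ of a unit vector of $L$ is orthogonal to $X$. Since curvature decreases in $L$, we get $1\leq\deg L\leq-\int B(X,Y)\,dA$.
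\end{proof}

\begin{theorem}\label{thm:curves}
Let $(M^n,g)$ be a compact K\"ahler manifold with $\lambda(g)>(2\kappa+1)^{-2}$, where $0<\kappa\leq\frac2{n-1}$. Put $\delta=1-\frac12(n-1)\kappa$. Then $M$ has positive Ricci curvature. Every rational curve in $M$ has degree greater than $2\delta$, and every rational curve which is not free has degree greater than $2\delta/\kappa$.
\end{theorem}

\begin{proof}
Complete a unit vector $X$ to a unitary frame $X,e_2,\ldots,e_n$. By Lemma \ref{lem:pt},
$$Ric(X,\overline X)=H(X)+\sum_{j\geq2}B(X,e_j)>\delta H(X)\geq0 .$$
Hence the degree of a rational curve $f$ exceeds $\delta\int H(X)\,dA$, which is at least $2\delta$. If $f$ is not free, take $Y$ as in Lemma \ref{lem:int}. Lemma \ref{lem:pt} then gives
$$\kappa\int H(X)\,dA>-2\int B(X,Y)\,dA\geq2 ,$$
so the degree exceeds $2\delta/\kappa$.
\end{proof}

\section{Proof of Theorems \ref{thm:surf}, \ref{thm:three} and \ref{thm:third}}

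Let $(M^2,g)$ be a compact K\"ahler surface with $\lambda(g)>\frac1{25}$. Theorem \ref{thm:curves} with $\kappa=2$ shows that the Ricci curvature is positive, so $M$ is a del Pezzo surface. It is therefore $\PP^2$, $\PP^1\times\PP^1$, or the blow-up of $\PP^2$ at between one and eight points in general position.

Now let $\lambda(g)>\frac19$. Theorem \ref{thm:curves} with $\kappa=1$ shows that every rational curve has degree greater than $1$. An exceptional curve of a blow-up has degree $1$. So only $\PP^2$ and $\PP^1\times\PP^1$ remain. This proves Theorem \ref{thm:surf}. \qed

\medskip

We turn to dimension three. If $\lambda(g)>\frac19$, then Theorem \ref{thm:curves} with $\kappa=1$ gives positive Ricci curvature, so $M^3$ is Fano. Assume from now on that $\lambda(g)>\frac14$. Taking $\kappa=\frac12$ we have $\delta=\frac12$, and we obtain:
\begin{quote}
{\em every rational curve in $M$ has degree at least $2$, and those of degree $2$ are free.}
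\end{quote}
By the theorem of Dedieu and H\"oring \cite{DH}, a Fano $n$-fold on which all rational curves have degree at least $n$ is a projective space or a quadric. So we may assume that $M$ contains a rational curve of degree $2$.

Let $S$ be an irreducible component of the normalized space of rational curves on $M$ whose members have degree $2$, and let $U\to S$ be the universal $\PP^1$-bundle. Since $2$ is the least possible degree, $S$ is projective. For each member $f$, the bundle $f^*T_M$ is nef of degree $2$, and it contains a line subbundle of degree at least $2$. Hence $f^*T_M\cong\OO(2)\oplus\OO^{\oplus2}$. By the deformation theory of free curves \cite[II.2, II.3]{Kollar}, $S$ is a smooth surface and the evaluation map $U\to M$ is \'etale. A Fano manifold is simply connected, so $U\cong M$. The surface $S$ is rationally connected, hence rational. Its Brauer group is therefore trivial, and $M=\PP(E)$ for a vector bundle $E$ of rank two on $S$.

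To identify $E$ we use sections over curves, as in Lemma 4.3 of \cite{NWZ}. Let $C\subset S$ be a smooth rational curve. Its preimage in $M$ is a Hirzebruch surface ${\mathbb F}_e$, with $e\geq0$. The section of self-intersection $-e$ has degree $2+C^2-e$ in $M$. As this is at least $2$, we get
\begin{equation}\label{eq:e}
0\leq e\leq C^2 .
\end{equation}
In particular $S$ has no smooth rational curve of negative self-intersection, so $S$ is $\PP^1\times\PP^1$ or $\PP^2$.

If $S=\PP^1\times\PP^1$, then (\ref{eq:e}) gives $e=0$ on every ruling. After a twist by a line bundle, $E$ is trivial on the fibers of the first projection, so it is the pull-back of a bundle $E'$ on $\PP^1$. Restricting to a fiber of the second projection shows that the two summands of $E'$ have equal degree. Thus $M=\PP^1\times\PP^1\times\PP^1$.

If $S=\PP^2$, then on every line we have $e\in\{0,1\}$ and $e\equiv c_1(E)$ modulo $2$. So the splitting type of $E$ is the same on all lines. By Van de Ven's theorem \cite{VdV}, such a bundle of rank two is either split or a twist of $T_{\PP^2}$. Up to a twist, $E$ is therefore $\OO^{\oplus2}$, $\OO\oplus\OO(-1)$ or $T_{\PP^2}$. The second case is the blow-up of $\PP^3$ at a point, which Corollary \ref{cor:neg} excludes. The other two give $\PP^1\times\PP^2$ and the flag threefold. This proves Theorem \ref{thm:three}. \qed

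\medskip

Finally, let $M^n$ be as in Theorem \ref{thm:third}. Scale the metric so that $c_0\leq H\leq2$, with $c_0>\frac23$. Since $b_2=1$, the Ricci form is cohomologous to $\gamma\omega$ for a constant $\gamma$. The trace of the Ricci form is $\frac12n(n+1)$ times the average of $H$ over the unit sphere. Integrating over $M$ gives
$$\gamma\geq\tfrac12(n+1)c_0>\tfrac13(n+1).$$
In particular $M$ is Fano.

A rational curve $f$ has degree $\gamma d$, where $d=\int dA$. By Lemma \ref{lem:int} we have $2\leq\int H(X)\,dA\leq2d$. So $d\geq1$, and the degree exceeds $\frac{n+1}{3}$.

Now suppose that the degree is at most $n+1$, so that $d<3$. Averaging (\ref{eq:expand}) with $t=\frac12$, we get for every orthonormal pair
$$B(X,Y)\geq c_0-\tfrac14\big(H(X)+H(Y)\big)\geq c_0-1>-\tfrac13 .$$
Hence $\int B(X,Y)\,dA>-1$ for every choice of $Y$, and $f$ is free by Lemma \ref{lem:int}. This proves Theorem \ref{thm:third}. \qed

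\section{Appendix: Surfaces with $\lambda(g)=\frac19$}

Suppose that $(M^2,g)$ is a compact K\"ahler surface with $\lambda(g)\geq\frac19$, and that $C\subset M$ is a smooth rational curve with $C^2=-1$. We show that the curvature along $C$ is determined up to scale.

Let $X$ and $Y$ be unit vectors tangent and normal to $C$. By (\ref{eq:gauss}),
$$\int_C\big(H(X)+2B(X,Y)\big)\,dA=2+2C^2-\int_C|\sigma|^2\,dA\leq0 .$$
The integrand on the left is nonnegative by Lemma \ref{lem:pt}, so it vanishes identically.

Fix a point of $C$, and scale the metric so that $H_{\min}=1$ at this point. Then $H_{\max}\leq9$ there. The left hand side of (\ref{eq:key}), with $\kappa=1$, is zero. This forces
$$H(Y)=H_{\max}=9,\qquad H(Z_{1/3,\,\theta})=1\quad\mbox{for all }\theta .$$
Comparing Fourier coefficients in (\ref{eq:expand}) at $t=\frac13$, we find $c=0$ and $2a+b=0$. Since $H$ is maximal at $Y$, the term of order $\sqrt r$ in (\ref{eq:expand}) must vanish as $r\to0$. So $b=0$, and then $a=0$.

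Thus $H(Z_{t,\theta})$ is a polynomial in $t$ alone, of degree at most two. It takes its minimum value $1$ at $t=\frac13$, and the value $9$ at $t=1$. Therefore
$$H(Z_{t,\theta})=1+18\,\big(t-\tfrac13\big)^2 ,\qquad 0\leq t\leq 1.$$
In particular, {\em the normal line of $C$ is the only complex line on which $H$ attains its maximum at the given point.} It follows that two such curves cannot meet transversally.

By Theorem \ref{thm:surf}, $M$ is a del Pezzo surface. If it is the blow-up of $\PP^2$ at two or more points, consider the exceptional curve over the first point and the proper transform of the line through the first two. These are $(-1)$-curves meeting transversally, which is impossible. On the other hand, $\PP^2$ and $\PP^1\times\PP^1$ have metrics with $\lambda=1$ and $\lambda=\frac12$, and Theorem \ref{thm:ex} applies to ${\mathbb F}_1$. We have proved the following.

\begin{theorem}
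A compact complex surface admits a K\"ahler metric with $\lambda(g)\geq\frac19$ if and only if it is biholomorphic to $\PP^2$, $\PP^1\times\PP^1$ or ${\mathbb F}_1$.
\end{theorem}

\end{document}
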